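\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,fullpage}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\proof}{\noindent{\it Proof}\;\;}
\newcommand{\qed}{\hfill$\Box$\medskip}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\pt}{\partial_t}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cI}{\mathcal I}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cU}{\mathcal U}

\begin{document}
\title{Hard body dynamics as the stiff limit of undamped nonlinear elastodynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
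We study finitely many convex, nonlinearly elastic bodies in three dimensions, in exact frictionless contact and without damping. The stored energy includes a small conservative third-gradient term, which leaves no trace in the limit. We prove that, as the stiffness tends to infinity, every weak solution obeying the energy inequality converges to the rigid motion with perfectly elastic collisions, as long as these collisions are binary and not grazing. Within each collision the force obeys Hertz's law. As an application we determine the outcome of a simultaneous impact in a row of balls.
\end{abstract}

\section{Introduction}

This article concerns the passage from elastic bodies to rigid ones when collisions occur. Rigid body mechanics contains no law of impact, and one has to be postulated (\cite{ballard,stewart}). For non-spherical bodies even the conservation of energy, momentum and angular momentum does not single one out (\cite{wilkinson}). The law used for billiards and in kinetic theory, a normal impulse with coefficient of restitution one, is meant to describe very stiff elastic solids. It does not follow from the absence of dissipation, because an impact can leave energy behind in vibrations. For two bars of unequal length a fixed fraction of the energy is lost in this way, however stiff they are (\cite{love}).

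Hertz \cite{hertz} treated the impact of rounded bodies by assuming that they are in static equilibrium at each instant. Rayleigh \cite{rayleigh} and Hunter \cite{hunter} checked the consistency of this assumption by computing the linear vibrations which Hertz's force would excite; see also \cite{johnson}. The rigorous derivations of elastic reflection in \cite{schatzman,bp} start from stiff potentials in finite dimensions, with no elastic waves present. For continua the mathematical theory has mainly addressed existence: see \cite{ls,kim} for the scalar wave equation and \cite{ejk} for viscoelastic materials. For large deformations, frictionless contact forces were constructed as measures in \cite{ph} for statics, and in \cite{cgk} for colliding viscoelastic solids. Both works use higher gradients in the energy. We are not aware of a derivation of the collision law for nonlinearly elastic bodies without damping.

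We give such a derivation for any number of uniformly convex bodies, which may spin, collide eccentrically and be made of different anisotropic materials. The stored energy density is
$$\e^{-2}W(\nabla y)+\tfrac\kappa2|\nabla^3y|^2,\qquad \e^{1/3}\le\kappa\le1,$$
and the bodies are not allowed to overlap. Weak solutions satisfying the energy inequality exist for all time (theorem \ref{exist}). As $\e\to0$ all of them converge to the hard body motion, and on the time scale $\e^{4/5}$ each collision follows Hertz's law (theorem \ref{main}). Neither uniqueness nor conservation of energy is assumed for $\e>0$. For equal balls this yields the hard sphere flow for almost all initial data.

The proof has three ingredients. The first is a pair of virial identities localized at the point of contact, of the type used in \cite{morawetz} for waves and in \cite{ks} for elastostatics. The second is a blow-up at that point, which produces the static contact problem together with non-negative energy defects. The third is a relative energy argument which removes the defects. Proving convergence by keeping such defects in the energy inequality, and then eliminating them with Gronwall's lemma, is the technique of measure-valued-strong uniqueness of \cite{bds,dst}. Here the coefficient in Gronwall's lemma is not integrable at first touch, so its exact size matters. If $Q$ is the indentation, a defect created at first touch would have to be at least of order $Q^{1/2}$, while the available energy is of order $Q^{5/2}$.

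Section \ref{hertzsec} contains the relative energy argument, in the setting of the limit problem. In section \ref{elsec} we define weak solutions, state the main theorem and reduce it to the study of one collision, which is carried out in section \ref{layer}. Section \ref{cradle} treats Newton's cradle, where several impacts occur at once. The existence proof is in appendix \ref{app}.

A comment on the third-gradient term is in order. It is conservative and does not enter the limit. As in the linearization result \cite{fk}, the higher gradient keeps $\nabla y$ uniformly close to a rotation, so that contact normals are defined and the surfaces cannot interlock. It gives no compactness on the scale of the contact: the energy bound still allows vibrations whose amplitude is much larger than the indentation. We do not treat $\kappa=0$, grazing collisions, or multiple collisions other than those of section \ref{cradle}, and we obtain no rate of convergence.

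\section{Relative energy for Hertzian contact}\label{hertzsec}

\subsection{The static problem}

Write $x=(\bar x,x_3)$, $\mathbb H_1=\{x_3<0\}$ and $\mathbb H_2=\{x_3>0\}$. Let $h$ be a positive definite quadratic form on $\R^2$, and let $\mathbb C_1,\mathbb C_2$ be symmetric tensors with $\mathbb C_iA:A\ge c|A+A^T|^2$. Let $\cU$ be the space of pairs $U=(U_1,U_2)$ with $U_i\in L^6(\mathbb H_i;\R^3)$ and $\nabla U_i\in L^2$. By Korn's inequality it is a Hilbert space for
$$\langle U,\varphi\rangle=\sum_{i=1,2}\int_{\mathbb H_i}\mathbb C_i\nabla U_i:\nabla\varphi_i\,dx .$$
The jump $[U]=(U_2-U_1)\cdot e_3$ on $\{x_3=0\}$ is continuous from $\cU$ to $L^2_{loc}(\R^2)$. A {\em test pair} is a pair of functions in $C_c^\infty(\R^3;\R^3)$. The Hertz potential is
\begin{equation}\label{V}
V(Q)=\min\{\tfrac12\|U\|^2:\ U\in\cU,\ [U]\ge Q-h\}.
\end{equation}

\begin{lemma}\label{static}
There is $\gamma>0$ such that $V(Q)=\gamma Q_+^{5/2}$. The infimum over the test pairs which satisfy the constraint is also $V(Q)$.
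\end{lemma}

\proof The admissible set is closed, convex and non-empty, and contains $0$ exactly when $Q\le0$. The formula follows from the scaling $U\mapsto QU(\cdot/\sqrt Q)$.

Let $U$ be admissible. Multiplication by a cut-off with values in $[0,1]$, equal to one on $\{h\le Q\}$, preserves admissibility. So we may assume that $U$ has bounded support. Mollify in $\bar x$. The result is continuous up to the boundary and satisfies the constraint up to a uniformly small error. It can be approximated by test pairs both uniformly and in $\cU$. Finally, restore the constraint by adding a small multiple of a fixed test pair whose jump is non-negative, and at least one on a large disc.\qed

\noindent For isotropic bodies and $h=|\bar x|^2/2\rho$, Hertz's solution gives $V'(Q)=\frac43E^*\rho^{1/2}Q^{3/2}$, with $E^*$ the usual contact modulus (\cite{johnson}).

\subsection{Dissipative contact states}

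The next definition records what survives of the dynamics near a point of contact. In it $Q$ is the indentation and $F$ is the force. The numbers $K,E,G$ are the local kinetic, elastic and third-gradient energies, including any part carried by oscillations or concentrations.

\begin{definition}\label{state}\rm
A point $(Q,F,K,E,G)\in\R\times[0,\infty)^4$ is a {\em dissipative contact state} if there are $U\in\cU$ and a measure $\mu\ge0$ on $\R^2$, of total mass $F$, such that
\begin{gather}
[U]\ge Q-h,\qquad \tfrac12\|U\|^2\le E,\qquad \langle U,\varphi\rangle=\int[\varphi]\,d\mu\quad\text{for all test pairs }\varphi,\label{d1}\\
2(E+G-K)\le\int(Q-h)\,d\mu,\qquad 5E+G-7K=2QF.\label{d2}
\end{gather}
Its {\em relative energy} is $D=K+E+G-V(Q)$.
\end{definition}

\begin{lemma}\label{force}
For a dissipative contact state $D\ge K+G\ge 0$. If $Q\le0$ then $F=0$. If $Q>0$ then
\begin{equation}\label{fb}
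F\le9\gamma Q^{3/2},\qquad -7D\le 2Q\bigl(F-V'(Q)\bigr)\le D .
\end{equation}
\end{lemma}

\proof Write $V=V(Q)$. By \eqref{d1} we have $E\ge V$, which is the first claim. Subtracting the equality in \eqref{d2} from three times the inequality gives
\begin{equation}\label{mor}
K+E+5G+3\int h\,d\mu\le QF .
\end{equation}
If $Q\le0$ this forces $E=0$, hence $U=0$ and $\mu=0$.

Let $Q>0$. For an admissible test pair, $\int(Q-h)\,d\mu\le\langle U,\varphi\rangle\le\sqrt{2E}\,\|\varphi\|$. By lemma \ref{static},
\begin{equation}\label{cs}
\int(Q-h)\,d\mu\le2\sqrt{EV}\le E+V .
\end{equation}
By \eqref{mor} the left side is at least $\frac23QF$, and $E\le QF$. Thus $QF\le9V$. Also, \eqref{cs} and \eqref{d2} give $E-V\le2K$. Since $2QV'(Q)=5V$,
$$2Q(F-V')=5(E-V)+G-7K=D+4(E-V-2K).$$
The middle expression is at least $-7D$, and the last is at most $D$.\qed

Given $M,w>0$, the {\em Hertz solution} $Q_H$ is defined by
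\begin{equation}\label{hode}
MQ_H''=-V'(Q_H),\qquad Q_H(s)=ws\ \text{ for }s\le0 .
\end{equation}
It returns to zero in finite time with velocity $-w$, so that $\int V'(Q_H)\,ds=2Mw$.

\begin{theorem}\label{uniq}
Let $Q\in W^{2,1}_{loc}([0,\infty))$ satisfy $Q(0)=0$, $Q'(0)=w$ and $MQ''=-F$. Suppose that for almost every $s$ there is a dissipative contact state $(Q(s),F(s),K,E,G)$ with
\begin{equation}\label{len}
K+E+G\le\tfrac M2\bigl(w^2-Q'(s)^2\bigr).
\end{equation}
Then $Q=Q_H$, $K=G=0$ and $E=V(Q)$.
\end{theorem}

\proof Put $\cD=\frac M2(w^2-Q'^2)-V(Q)$. Then $\cD\ge D\ge0$, $\cD(0)=0$ and $\cD'=Q'(F-V'(Q))$. For small $s>0$ both $Q$ and $Q'$ are positive, and \eqref{fb} gives
$$\cD\le CQ^{5/2},\qquad \cD'\le\frac{Q'}{2Q}\,\cD .$$
So $Q^{-1/2}\cD$ is non-increasing and tends to zero as $s\to0$. Hence $\cD=0$ for small $s$.

On the maximal interval $(0,s_1)$ where $Q>0$ we have $|\cD'|\le\frac72|Q'|Q^{-1}\cD$. By Gronwall's lemma $\cD=0$ there. Thus $F=V'(Q)$ and $Q=Q_H$ on $(0,s_1)$, and $Q'(s_1)=-w$. For $s>s_1$ we have $Q'\le-w$ because $F\ge0$, while $|Q'|\le w$ by \eqref{len}. So $Q=Q_H$ and $\cD=0$ throughout.\qed

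\section{Nonlinear elastodynamics with frictionless contact}\label{elsec}

\subsection{Weak solutions}

We consider $N$ bodies of unit density under the following hypotheses.
\begin{itemize}
\item[(H1)] Each $\Omega_i\subset\R^3$ is open, bounded and convex, with centroid $0$. Its boundary is smooth and has positive definite second fundamental form.
\item[(H2)] Each $W_i:\R^{3\times3}\to[0,\infty]$ is Borel, is $C^3$ near $SO(3)$, and satisfies $W_i(\Id)=0$, $W_i(RA)=W_i(A)$ for $R\in SO(3)$, and $W_i(A)\ge c\operatorname{dist}^2(A,SO(3))$.
\item[(H3)] $\kappa=\kappa(\e)$ satisfies $\e^{1/3}\le\kappa\le1$.
\end{itemize}
No convexity or upper bound is imposed on $W_i$. The potential energy of $y=(y_1,\dots,y_N)$ is
$$\mathcal P(y)=\sum_i\int_{\Omega_i}\e^{-2}W_i(\nabla y_i)+\tfrac\kappa2|\nabla^3y_i|^2\,dX .$$
A {\em rigid placement} is a map $X\mapsto c+RX$ with $R\in SO(3)$. The initial data are always non-overlapping rigid placements $y_i^0$ with rigid velocity fields $v^0_i$, independent of $\e$. Their kinetic energy is $\cE_0$. Throughout, $\e$ is small and constants do not depend on it.

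We use the rigidity theorem \cite[Theorem 3.1]{fjm}: on a bounded Lipschitz domain, for each $y\in H^1$ there is $R\in SO(3)$ with $\|\nabla y-R\|_{L^2}\le C\|\operatorname{dist}(\nabla y,SO(3))\|_{L^2}$.

\begin{lemma}\label{dec}
Let $\mathcal P=\mathcal P(y)\le\cE_0$. Let $r_i=c_i+R_iX$ be the rigid placement nearest to $y_i$ in $L^2$, and write $y_i=r_i+R_iu_i$. Then $(c_i,R_i)$ is a smooth function of $y_i\in L^2$ with bounded derivative, $\int u_i=\int X\times u_i=0$, and
\begin{gather}
\|u_i\|_{H^1}\le C\e\mathcal P^{1/2},\qquad\|u_i\|_{H^2}\le C\e^{1/2}\kappa^{-1/4}\mathcal P^{1/2},\qquad\|u_i\|_{H^3}\le C\kappa^{-1/2}\mathcal P^{1/2},\label{sob}\\
\|\nabla u_i\|_{L^\infty}\le C\e^{1/8},\qquad\|u_i\|_{L^\infty}\le C\e^{17/24}.\label{sup}
\end{gather}
\end{lemma}

\proof By rigidity and Poincar\'e's inequality, $y_i$ lies within $C\e\mathcal P^{1/2}$ of some rigid placement in $H^1$. The same holds for $r_i$, because all norms on affine maps are equivalent. The nearest point projection is smooth near the manifold of rigid placements, and the two integral conditions express orthogonality to that manifold. The rest of \eqref{sob} follows by interpolation. For \eqref{sup} use (H3) and Agmon's inequalities
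$$\|\nabla u\|_{L^\infty}\le C\|u\|_{H^1}^{1/4}\|u\|_{H^3}^{3/4},\qquad\|u\|_{L^\infty}\le C\|u\|_{H^1}^{1/2}\|u\|_{H^2}^{1/2}.\eqno\Box$$

Since $\Omega_i$ is convex, $y_i$ is therefore a $C^1$ diffeomorphism of $\overline\Omega_i$ onto its image. Let $n_i(X)$ be the outer unit normal of the image at $y_i(X)$. Then $n_i=R_in_i^0+O(\e^{1/8})$, where $n^0_i$ is the normal of $\Omega_i$.

Let $\cX$ be the space of motions whose components lie in $L^\infty_{loc}([0,\infty);H^3)\cap W^{1,\infty}_{loc}([0,\infty);L^2)$. Such motions are continuous in time with values in $C^1$.

\begin{definition}\label{weak}\rm
A {\em weak solution} consists of $y\in\cX$ with $y(0)=y^0$, and Radon measures $\lambda_{ij}\ge0$ on $[0,\infty)\times\partial\Omega_i\times\partial\Omega_j$ for $i<j$, such that:
\begin{itemize}
\item[(i)] $\frac12\sum_i\|\pt y_i\|_{L^2}^2+\mathcal P(y)\le\cE_0$ for almost every $t$;
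\item[(ii)] the sets $y_i(t,\Omega_i)$ are pairwise disjoint, and $\lambda_{ij}$ is supported in $\{y_i(t,X)=y_j(t,Y)\}$;
\item[(iii)] for all $\phi\in\cX$ which vanish for large $t$,
\begin{multline}\label{eq}
\sum_i\iint\Bigl(-\pt y_i\cdot\pt\phi_i+\e^{-2}DW_i(\nabla y_i):\nabla\phi_i+\kappa\nabla^3y_i:\nabla^3\phi_i\Bigr)dXdt-\sum_i\int v_i^0\cdot\phi_i(0)\,dX\\
=\sum_{i<j}\int n_i(t,X)\cdot\bigl(\phi_j(t,Y)-\phi_i(t,X)\bigr)\,d\lambda_{ij}.
\end{multline}
\end{itemize}
The time marginal of $\lambda_{ij}$ is called the {\em impulse measure} of the pair.
\end{definition}

\begin{theorem}\label{exist}
Under (H1)--(H3), a weak solution exists for every sufficiently small $\e$.
\end{theorem}

This is proved in appendix \ref{app}. At a point of contact $n_j(Y)=-n_i(X)$, and therefore
\begin{equation}\label{star}
n_i\cdot(c_j-c_i)=n_i^0(X)\cdot X+n_j^0(Y)\cdot Y+O(\e^{1/8})\ge c>0 .
\end{equation}

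\subsection{The rigid limit}

Let $m_i=|\Omega_i|$, and let $J_i=J_i(R_i)$ be the inertia tensor of $R_i\Omega_i$. Rigid bodies with momenta $p_i$, and angular momenta $L_i$ about their centroids, move according to
\begin{equation}\label{rig}
\dot c_i=p_i/m_i,\qquad \dot R_i=(J_i^{-1}L_i)\times R_i .
\end{equation}
Their kinetic energy is $\cT=\frac12\sum_i(|p_i|^2/m_i+L_i\cdot J_i^{-1}L_i)$. In free motion $p_i$ and $L_i$ are constant.

Suppose that bodies $i$ and $j$ touch at $z$, where the outer normal of body $i$ is $\nu$. The {\em speed of approach} $w$ is the $\nu$-component of the velocity of body $i$ at $z$ relative to body $j$. An {\em impulse of size $\Lambda$} adds momentum $\Lambda\nu$ to body $j$ and $-\Lambda\nu$ to body $i$, both at $z$. Its effect is
\begin{equation}\label{imp}
w\mapsto w-\frac\Lambda M,\qquad\cT\mapsto\cT-w\Lambda+\frac{\Lambda^2}{2M},\qquad\frac1M=\sum_{l=i,j}\Bigl(\frac1{m_l}+\bigl|J_l^{-1/2}((z-c_l)\times\nu)\bigr|^2\Bigr).
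\end{equation}

\begin{definition}\rm
A {\em regular hard body motion} on $[0,T]$ is a rigid motion $\hat r$ which is free, with the closed bodies pairwise disjoint, except at finitely many times in $(0,T)$. At each of these exactly one pair touches, with $w>0$, and receives the impulse $2Mw$.
\end{definition}

Each collision determines a potential \eqref{V}. Take $\nu=e_3$, let $h$ be half the sum of the two second fundamental forms at $z$, and let $\mathbb C_l$ be the Hessian of $A\mapsto W_l(AR_l)$ at $\Id$.

\begin{theorem}\label{main}
Assume (H1)--(H3), and suppose that the initial data generate a regular hard body motion $\hat r$ on $[0,T]$. Let $y^\e$ be any weak solutions with these data. Then, as $\e\to0$:
\begin{itemize}
\item[(i)] $y_i^\e\to\hat r_i$ in $C([0,T];C^1(\overline\Omega_i))$. On compact subsets of $[0,T]$ containing no collision time, $\sum_i\|\pt y_i^\e-\pt\hat r_i\|_{L^2}^2+\mathcal P(y^\e)\to0$ in $L^\infty$.
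\item[(ii)] For each collision time $t_0$ there are times $t_\e\to t_0$ with the following property. Restrict the impulse measure of the colliding pair to a small neighbourhood of $t_0$, and push it forward by $s=\e^{-4/5}(t-t_\e)$. The result converges narrowly to $V'(Q_H(s))\,ds$, with $Q_H$ as in \eqref{hode}.
\end{itemize}
\end{theorem}

\begin{remark}\rm
For equal balls $\hat r$ is the hard sphere flow, with constant spins. For almost all initial positions and velocities this flow has only binary, non-grazing collisions, finitely many in bounded time (\cite{alexander}, \cite[Chapter 4]{gst}). For such data the theorem applies with $T$ arbitrarily large.
\end{remark}

We apply lemma \ref{dec} at each time and omit the index $\e$. Then $c_i,R_i$ are uniformly Lipschitz, $u\in\cX$, and $\pt u_i$ is bounded in $L^2$. Define the energy densities and the internal energy by
$$k_i=\tfrac12|\pt u_i|^2,\qquad f_i=\e^{-2}W_i(\Id+\nabla u_i),\qquad g_i=\tfrac\kappa2|\nabla^3u_i|^2,\qquad\cI=\sum_i\int(k_i+f_i+g_i)\,dX .$$
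Set $p_i=\int\pt y_i$ and $L_i=\int(y_i-c_i)\times\pt y_i$.

\begin{lemma}\label{lim}
For weak solutions,
\begin{equation}\label{split}
\cT+\cI\le\cE_0+C\e .
\end{equation}
The equations \eqref{rig} hold up to $O(\e)$, and the $\lambda_{ij}$ have uniformly bounded mass on bounded time intervals. Along a subsequence $y$ converges in $C^1$, locally uniformly in time, to a rigid motion without overlap. This limit satisfies \eqref{rig} and $\cT\le\cE_0$. Its momenta have locally bounded variation, and change only through normal impulses at points of contact, distributed according to the weak limits of the $\lambda_{ij}$.
\end{lemma}

\proof In $L^2$ we have $\pt y_i=\pt r_i+R_i\pt u_i+O(\e)$, and $R_i\pt u_i$ is orthogonal to all rigid velocity fields of $r_i$. This gives \eqref{rig} up to $O(\e)$, and \eqref{split}. The mass bound follows from \eqref{star} on taking $\phi_i=\theta(t)c_i(t)$ in \eqref{eq}, with $\theta\ge0$.

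Next take $\phi_i=\theta(t)b$ and $\phi_i=\theta(t)\,b\times(y_i-c_i)$ for one $i$, with $b\in\R^3$. The elastic terms vanish by frame indifference. Hence $dp_i$ and $dL_i$ are the total contact force on body $i$ and its moment about $c_i$. The theorems of Arzel\`a--Ascoli and Helly, with \eqref{sup}, give the limit.\qed

\noindent{\it Proof of theorem \ref{main}}\;\; Consider any limit given by lemma \ref{lim}. It moves freely while the bodies are apart, so it agrees with $\hat r$ up to the first collision. Suppose that it agrees with $\hat r$ up to a collision time $t_0$, and let $\Lambda_0$ be its impulse at $t_0$. Just before $t_0$ we have $\cT=\cE_0$. So \eqref{imp} and $\cT\le\cE_0$ give $\Lambda_0\le2Mw$. Proposition \ref{one} below gives $\Lambda_0\ge\int V'(Q_H)\,ds=2Mw$.

The outgoing velocities are thus those of $\hat r$. The gap between the two bodies in the direction $\nu$ has right derivative $w>0$ at $t_0$. They therefore separate, and the limit agrees with $\hat r$ up to the next collision. By induction it equals $\hat r$ on $[0,T]$, and the whole family converges.

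Away from collision times $p_i$ and $L_i$ are locally constant for small $\e$, and $\cT\to\cE_0$. So $\cI\to0$ there by \eqref{split}, which proves (i). The total impulse near $t_0$ tends to $2Mw$, and this is the mass of the limit in proposition \ref{one}. Hence (ii) follows.\qed

\section{Analysis of one collision}\label{layer}

We use the two lengths
$$a=\e^{2/5},\qquad\delta=\e^{7/10}.$$
The radius of Hertzian contact is of order $a$, and the indentation and duration are of order $a^2$. Note that
\begin{equation}\label{scales}
a^2\ll\delta\ll a,\qquad\|u_i\|_{L^\infty}=o(\delta),\qquad\e^{1/8}\delta=\e^{1/40}a^2 .
\end{equation}

\subsection{Virial identities}

We allow rigid changes, depending on $\e$, of the spatial frame and of the reference configurations. These replace $W_i$ by rotated copies, which converge along a subsequence. Bodies $1$ and $2$ are {\em in contact position} on a time interval $\Delta$ of length $O(\delta)$ if, after such changes:
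\begin{itemize}
\item $0\in\partial\Omega_i$ and $\Omega_i\subset\mathbb H_i$ for $i=1,2$;
\item $r_i(t,X)=z_i(t)+R_i(t)X$, with $|R_i-\Id|+|z_1-z_2|\le C\delta$ on $\Delta$;
\item during $\Delta$ no third body touches them within a fixed distance of $X=0$.
\end{itemize}
Assume this, and put
$$\lambda=\lambda_{12},\qquad q(t)=e_3\cdot(z_1-z_2),\qquad H(X,Y)=Y_3-X_3 .$$
By (H1), $H\ge c(|X|^2+|Y|^2)$ on $\overline\Omega_1\times\overline\Omega_2$.

On the support of $\lambda$ we have $r_1(X)-r_2(Y)=R_2u_2(Y)-R_1u_1(X)=o(\delta)$. The third component of the left side is $q-H+O(\delta|X|+\delta|Y|)$. It follows that, on this support and for $t\in\Delta$,
\begin{equation}\label{supp}
|X|^2+|Y|^2+H+|X-Y|\le C\delta,\qquad q-H=o(\delta),\qquad n_1=e_3+O(\e^{1/8}).
\end{equation}

Let $\chi(X)=\chi_0(\log|X|/\log\e)$, where $\chi_0$ is smooth and non-decreasing, zero below $\frac14$ and one above $\frac13$. Then $\chi$ is supported in $|X|\le\e^{1/4}$. It equals one for $|X|\le\e^{1/3}$, in particular at all the contact points in \eqref{supp}. Moreover $|\nabla^l\chi|\le C|X|^{-l}/|\log\e|$ for $l=1,2,3$. Define the local energies
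$$(K_\e,E_\e,G_\e)(t)=\sum_{i=1,2}\int\chi\,(k_i,f_i,g_i)\,dX .$$

\begin{lemma}\label{vir}
For Lipschitz $\theta$ vanishing outside $\Delta$,
\begin{align}
\int\theta\,(2E_\e+2G_\e-2K_\e)\,dt&=\int\theta\,(q-H)\,d\lambda+O(\mathrm{err}(\theta)),\label{A}\\
\int\theta\,(3K_\e-E_\e+3G_\e)\,dt&=-2\int\theta H\,d\lambda+O(\mathrm{err}(\theta)),\label{B}
\end{align}
where
$$\mathrm{err}(\theta)=\int|\theta|\Bigl(\frac{\cI}{|\log\e|}+\e^{3/8}\Bigr)dt+\e^{1/40}a^2\int|\dot\theta|\,dt .$$
\end{lemma}

\proof Write $R_i^T\pt y_i=\pt u_i+b_i$, where $b_i=R_i^T(\pt r_i+\dot R_iu_i)$ is bounded in $C^1$. Let $\psi\in\cX$ be supported in $|X|\le\e^{1/4}$ on bodies $1$ and $2$. Taking $\phi_i=\theta R_i\psi_i$ in \eqref{eq} gives
\begin{multline}\label{test}
\sum_{i=1,2}\iint\theta\Bigl(-(\pt u_i+b_i)\cdot\pt\psi_i+\e^{-2}DW_i(\Id+\nabla u_i):\nabla\psi_i+\kappa\nabla^3u_i:\nabla^3\psi_i\Bigr)dXdt\\
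=\int\theta\,n_1\cdot\bigl(R_2\psi_2(Y)-R_1\psi_1(X)\bigr)d\lambda+O\Bigl(\sup_t\|\psi\|_{L^2}\int|\dot\theta|\,dt\Bigr).
\end{multline}
Both choices of $\psi$ below have $\|\psi\|_{L^2}\le C\e$, so the last term is $O(\mathrm{err})$. An error $O(\e^{1/8}\delta)$ in the factor multiplying $\theta\,d\lambda$ is also acceptable, because $\lambda$ has bounded mass and $\sup|\theta|\le\int|\dot\theta|$.

We drop the index $i$ in volume integrals. By (H2), \eqref{sob} and \eqref{sup},
\begin{equation}\label{tay}
|DW|\le C|\nabla u|,\qquad\e^{-2}\|u\|_{H^1}^2\le C\cI,\qquad\int\bigl|\e^{-2}DW:\nabla u-2f\bigr|\le C\e^{1/8}\cI .
\end{equation}
By \eqref{sob}, the bound $\kappa\le1$ and Hardy's inequality $\|u/|X|\|_{L^2}\le C\|u\|_{H^1}$,
\begin{equation}\label{low}
\kappa\int|\nabla^3u|\Bigl(\e^{-1/3}|\nabla^2u|+\e^{-2/3}|\nabla u|+\e^{-2/3}\frac{|u|}{|X|}\Bigr)\le C\e^{1/6}\cI .
\end{equation}

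{\em Proof of \eqref{A}.} Take $\psi=\chi u$. The terms in which $\chi$ is differentiated are $O(\cI/|\log\e|)$, by \eqref{tay}, \eqref{low} and Hardy's inequality. The term containing $b$ is $O(\|\chi\|_{L^2})=O(\e^{3/8})$. The remaining volume terms give the left side of \eqref{A}. On the support of $\lambda$,
$$n_1\cdot(R_2u_2-R_1u_1)=n_1\cdot\bigl(r_1(X)-r_2(Y)\bigr)=q-H+O(\e^{1/8}\delta).$$

{\em Proof of \eqref{B}.} Near $0$ write $\partial\Omega_i$ as a graph $X_3=h_i(\bar X)$, and set
$$\xi_i=\chi\,\bigl(X+(\bar X\cdot\nabla h_i-h_i)e_3\bigr).$$
This field is tangent to $\partial\Omega_i$, and
$$\nabla\xi=\chi\Id+O(1/|\log\e|),\qquad|\nabla^2\xi|\le C\e^{-1/3},\qquad|\nabla^3\xi|\le C\e^{-2/3}.$$
We want to take $\psi=(\nabla u)\xi$, which need not lie in $\cX$. Let $T_\eta$ be the flow of $\xi$ on $\overline\Omega$, and use instead $\psi^\eta=(u\circ T_\eta-u\circ T_{-\eta})/2\eta$. Let $\eta\to0$ with $\e$ fixed. Then $\psi^\eta\to(\nabla u)\xi$ uniformly on $\Delta\times\overline\Omega$, and boundedly in $H^1$ for each $t$.

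Let $B(v,v')$ be either $\int v\cdot v'$ on $L^2$, or $\int\nabla^3v:\nabla^3v'$ on $H^3$. A change of variables shows that $B_\eta(v,v')=B(v\circ T_\eta,v'\circ T_\eta)$ is a smooth family of bounded symmetric forms. Hence
$$B\Bigl(v,\frac{v\circ T_\eta-v\circ T_{-\eta}}{2\eta}\Bigr)=\frac{(B_\eta-B)(v\circ T_{-\eta},v)}{2\eta}\longrightarrow\frac12\frac{d}{d\eta}B_\eta(v,v)\Big|_{\eta=0}.$$
The limit is continuous in $v$. For smooth $v$ it equals $B(v,(\nabla v)\xi)$, which we integrate by parts. There are no boundary terms, since $\xi$ is tangent. Up to errors $O(\cI/|\log\e|)$, controlled by \eqref{tay} and \eqref{low}, the three main volume terms in \eqref{test} therefore tend to
\begin{align*}
\int k\dv\xi&\simeq3\int\chi k,\\
\int-f\dv\xi+\e^{-2}DW:(\nabla u\nabla\xi)&\simeq-\int\chi f,\\
\int-g\dv\xi+3\kappa\,\partial_\alpha\xi_l\,\partial_{\alpha\beta\gamma}u\cdot\partial_{l\beta\gamma}u&\simeq3\int\chi g .
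\end{align*}
The term containing $b$ tends to $\int\pt u\cdot\dv(b\otimes\xi)=O(\e^{3/8})$. All these limits are dominated in $t$.

It remains to compute the contact term. The vectors $(\nabla y_i)\xi_i=R_i\xi_i+R_i(\nabla u_i)\xi_i$ are tangent to the deformed boundaries, so both are orthogonal to $n_1$. The factor multiplying $\theta\,d\lambda$ is thus $-n_1\cdot(R_2\xi_2(Y)-R_1\xi_1(X))$. At boundary points with $\chi=1$ we have $\xi_i=X+X_3e_3+O(|X|^3)$. By \eqref{supp},
$$R_2\xi_2(Y)-R_1\xi_1(X)=Y-X+He_3+O(\delta^{3/2}).$$
This vector is $O(\delta)$, and its third component is $2H+O(\delta^{3/2})$. So the factor is $-2H+O(\e^{1/8}\delta)$.\qed

The sum of the left sides of \eqref{A} and \eqref{B} is $\int\theta(K_\e+E_\e+5G_\e)\,dt$. Consequently
\begin{equation}\label{AB}
\int\theta\,(3H-q)\,d\lambda\le C\,\mathrm{err}(\theta)\qquad\text{if }\theta\ge0 .
\end{equation}

\subsection{Blow-up at the point of contact}

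\begin{lemma}\label{blow}
Let the bodies be in contact position on $\Delta$. Let $t_\e\in\Delta$ satisfy $q(t_\e)=O(a^2)$, and put $s=(t-t_\e)/a^2$. Let $S$ be an open interval, each compact subset of which corresponds to times in $\Delta$ for small $\e$. Then, along a subsequence and on $S$:
\begin{itemize}
\item $q/a^2\to Q$ locally uniformly;
\item $(K_\e,E_\e,G_\e)\to(K,E,G)$ weak* in $L^\infty_{loc}$;
\item the impulse measure converges vaguely to $F\,ds$, with $F\in L^1_{loc}$.
\end{itemize}
For almost every $s$, $(Q,F,K,E,G)(s)$ is a dissipative contact state.
\end{lemma}

\proof The first two limits exist because $\dot q$ and $\cI$ are bounded. We use $\theta(t)=a^{-2}\vartheta(s)$ with $0\le\vartheta\in C_c^1(S)$, for which $\mathrm{err}(\theta)\to0$.

{\em The pressure.} Let $\mu_\e$ be the image of $\lambda$ under $(t,X,Y)\mapsto(s,\bar X/a)$. On the support of $\lambda$, \eqref{supp} shows that $(X-Y)/a$ and $X_3/a$ tend to zero. Also $H/a^2\ge c|\bar X/a|^2$, and $H/a^2-h(\bar X/a)\to0$ uniformly where $\bar X/a$ is bounded. By \eqref{AB}, $\int\vartheta|\bar x|^2d\mu_\e\le C$. So along a subsequence $\mu_\e\to\mu$ on $S\times\R^2$, with no mass escaping to $|\bar x|=\infty$. Pass to the limit in \eqref{A}, using $H\ge0$, and in twice \eqref{A} minus \eqref{B}, in which $H$ cancels. This gives
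\begin{equation}\label{l2}
\int2\vartheta(E+G-K)\,ds\le\int\vartheta(Q-h)\,d\mu,\qquad\int\vartheta(5E+G-7K)\,ds=2\int\vartheta Q\,d\mu .
\end{equation}

{\em The displacement.} Extend $u_i$ to $H^1(\R^3)$ by a bounded operator and put $U_i^\e(s,x)=a^{-2}u_i(t,ax)$. Since $a^5=\e^2$, the norms $\|\nabla U_i^\e\|_{L^2}+\|U_i^\e\|_{L^6}$ are bounded uniformly in $s$. Let $U$ be a weak* limit. The domains $\Omega_i/a$ converge to $\mathbb H_i$. Taylor expansion of $W_i$, with \eqref{sup}, and lower semicontinuity give $\frac12\|U(s)\|^2\le E(s)$.

For a test pair $\varphi$ take $\psi_i=a^2\varphi_i(X/a)$ in \eqref{test}. Then $\pt\psi=0$, $\|\psi\|_{L^2}=O(a^{7/2})$ and $\|\nabla^3\psi\|_{L^2}=O(a^{1/2})$. In the limit,
\begin{equation}\label{l1}
\int\vartheta\,\langle U,\varphi\rangle\,ds=\int\vartheta\,[\varphi]\,d\mu .
\end{equation}
Choose $[\varphi]\ge0$, with $[\varphi]\ge1$ on a given disc. Then \eqref{l1} shows that the part of $\mu$ over this disc has an absolutely continuous time marginal. Hence so does $\mu$. We may write $\mu=\mu_s\,ds$, with $\mu_s$ of mass $F(s)$. By separability, \eqref{l2} and \eqref{l1} hold pointwise for almost every $s$.

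{\em The constraint.} For $\bar x$ in a bounded set, let $X\in\partial\Omega_1$ and $Y\in\partial\Omega_2$ be the points near $0$ with horizontal part $a\bar x$. Put $\zeta=y_2(Y)-y_1(X)$, so that $\zeta=O(\delta)$. The set $\Omega_1$ contains $X+v$ whenever $|v|\le a$ and $v_3<-Ca|v|$. Also $|\nabla y_1-\Id|\le C_1\e^{1/8}$. Suppose that $\zeta_3<-C_2\e^{1/8}|\zeta|$, with $C_2$ large. Then
$$v\mapsto\zeta+v-\bigl(y_1(X+v)-y_1(X)\bigr)$$
is a contraction of the ball $|v-\zeta|\le2C_1\e^{1/8}|\zeta|$. Its fixed point places $y_2(Y)$ in the open set $y_1(\Omega_1)$, contrary to definition \ref{weak}(ii). So $\zeta_3\ge-o(a^2)$ by \eqref{scales}. On the other hand
$$\zeta_3=-q+H+e_3\cdot\bigl(u_2(Y)-u_1(X)\bigr)+O(a\delta).$$
Divide by $a^2$. The traces of $U_i^\e$ on $\partial\Omega_i/a$ and on $\{x_3=0\}$ differ by $O(a^{1/2})$ in $L^2_{loc}$. The weak limit therefore satisfies $[U]\ge Q-h$.\qed

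\subsection{The approach and the rebound}

We return to the proof of theorem \ref{main}. Suppose that a sequence of solutions converges as in lemma \ref{lim}, and that the limit agrees with $\hat r$ up to a time $t_0$ at which bodies $1$ and $2$ collide. In a fixed small neighbourhood of $t_0$ no other pair is in contact.

Let $t_1$ be the first time in this neighbourhood at which $r_1(\Omega_1)$ and $r_2(\Omega_2)$ are at distance $\delta$. There is no contact before $t_1$, by \eqref{scales}. The time $t_1$ exists and tends to $t_0$. Otherwise a limit would move freely past $t_0$, and its bodies would overlap because $w>0$. Choose the frames so that $R_i(t_1)=\Id$, the two nearest points are $X=0$ and $Y=0$, and $z_2-z_1=\delta e_3$ at $t_1$. The bodies are then in contact position on $\Delta=[t_1,t_1+4\delta/w]$, and $q(t_1)=-\delta$.

Let $\Lambda(t)$ be the impulse measure of $[t_1,t]$. By \eqref{supp} the contact forces act, up to $o(1)$, at the point and in the direction of the limiting collision. So \eqref{imp} and \eqref{split} give, uniformly for almost every $t\in\Delta$,
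\begin{equation}\label{ode}
\dot q=w-\frac\Lambda M+o(1),\qquad\cI\le w\Lambda-\frac{\Lambda^2}{2M}+o(1).
\end{equation}

Small vibrations could bridge a gap much wider than $a^2$, and be amplified as the gap closes. The next lemma shows that they transmit no impulse in the limit. It is the reason for the logarithmic cut-off $\chi$.

\begin{lemma}\label{appr}
Fix $\sigma\in(0,1]$. For small $\e$, $q$ reaches $-\sigma a^2$ at a first time $t^\sigma\le t_1+2\delta/w$, and $\Lambda(t^\sigma)\to0$.
\end{lemma}

\proof Let $[t_1,t^*)$ be the maximal interval in $\Delta$ on which $q<-\sigma a^2$ and $\Lambda<Mw/4$. There $\dot q\ge w/2$, so that
\begin{equation}\label{log}
t^*\le t_1+\frac{2\delta}w,\qquad\int_{t_1}^{t^*}\frac{dt}{|q|}\le C|\log\e| .
\end{equation}
On all of $\Delta$ we have $\dot q\le2w$. Thus $q\le-\delta/2$ up to $t_2=t_1+\delta/4w$, and $\Lambda(t_2)=0$ by \eqref{supp}.

For $\tau\in[t_2,t^*]$ let $\theta=1/|q|$ on $[t_2,\tau]$. Continue $\theta$ linearly to zero at $t_1$ and at $\tau+|q(\tau)|/2w$, and by zero beyond these times. Then $q\le0$ on the support of $\theta$, and $\int|\dot\theta|\le2/(\sigma a^2)$. The two linear pieces contribute $O(1)$ to $\int\theta\,dt$. From \eqref{AB}, \eqref{ode} and \eqref{log},
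$$\Lambda(\tau)\le o(1)+\frac C{|\log\e|}\int_{t_2}^\tau\frac{\Lambda}{|q|}\,dt .$$
By \eqref{log} and Gronwall's lemma, $\Lambda(t^*)\to0$. Since $\Lambda$ is right continuous, maximality of $t^*$ forces $q(t^*)=-\sigma a^2$.\qed

\begin{proposition}\label{one}
Let $t_\e=t^\sigma+a^2/w$ with $\sigma=1$. In the variable $s=(t-t_\e)/a^2$ the impulse measure converges vaguely on $(-1/w,\infty)$ to $V'(Q_H)\,ds$.
\end{proposition}

\proof Apply lemma \ref{blow} with $S=(-1/w,\infty)$. By \eqref{ode} and Helly's theorem we may assume that $\dot q\to Q'$ for almost every $s$. Then \eqref{ode} gives $MQ''=-F$ and, since $K_\e+E_\e+G_\e\le\cI$, the inequality \eqref{len}. Lemma \ref{appr}, applied for every $\sigma$, gives $Q(s)=ws$ for $s\le0$. Since $F\in L^1_{loc}(S)$, the derivative $Q'$ is continuous at $0$. Theorem \ref{uniq} now gives $Q=Q_H$, whichever subsequence was chosen.\qed

This completes the proof of theorem \ref{main}.

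\section{Application: Newton's cradle and the Hertzian chain}\label{cradle}

When several impacts occur at once, conservation of energy does not determine the outcome even for balls on a line. In physics this case is modelled by point masses joined by Hertzian springs (\cite{hs,nesterenko}). We now derive that model.

Let the bodies be balls, placed in order along the $x_3$ axis, each touching the next. Let their initial velocities be $v_je_3$ with $v_1\ge\dots\ge v_N$, and let there be no spin. Let $V_j$ be the potential \eqref{V} of the contact between balls $j$ and $j+1$, and let $x(s)$ solve
\begin{equation}\label{chain}
m_jx_j''=V_{j-1}'(x_{j-1}-x_j)-V_j'(x_j-x_{j+1}),\qquad x_j(0)=0,\quad x_j'(0)=v_j,
\end{equation}
with $V_0=V_N=0$.

\begin{theorem}
Assume (H2) and (H3). For any weak solutions with these data,
$$\e^{-4/5}\bigl(c_j(\e^{4/5}s)-c_j(0)\bigr)\to x_j(s)e_3\qquad\text{locally uniformly in }s\ge0 .$$
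The limits $v_j^+=\lim_{s\to\infty}x_j'(s)$ exist. In every rigid limit given by lemma \ref{lim}, the balls leave the impact with velocities $v_j^+e_3$ and without spin.
\end{theorem}

\proof Extend the solutions to $t<0$ by uniform translation of each ball. Then \eqref{eq} holds across $t=0$ with no initial term. Each adjacent pair is in contact position on $[-\delta,\delta]$, and the cut-offs at different contacts have disjoint supports. Apply lemma \ref{blow} to each pair, with $t_\e=0$ and $S=\R$.

By \eqref{supp} the forces are parallel to $e_3$ up to $o(1)$. So along a subsequence the rescaled centres converge to limits $\tilde x_je_3$, with
$$m_j\tilde x_j''=F_{j-1}-F_j,\qquad Q_j=\tilde x_j-\tilde x_{j+1},\qquad F_0=F_N=0 .$$
Let $D_j$ be the relative energy at contact $j$. By \eqref{split},
\begin{equation}\label{cD}
\cD:=\cE_0-\tfrac12\sum m_j\tilde x_j'^2-\sum V_j(Q_j)\ge\sum D_j,\qquad\cD'=\sum Q_j'\bigl(F_j-V_j'(Q_j)\bigr).
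\end{equation}
Also
\begin{equation}\label{coop}
Q_j''=\frac{F_{j-1}}{m_j}+\frac{F_{j+1}}{m_{j+1}}-\Bigl(\frac1{m_j}+\frac1{m_{j+1}}\Bigr)F_j .
\end{equation}
By lemma \ref{force}, the first assertion follows once we show that $\cD\equiv0$. We have $\cD=0$ for $s\le0$. Suppose that there is a last time up to which $\cD$ vanishes, and move it to $s=0$. From now on $s>0$ is small.

Contacts with $Q_j(0)<0$, or with $Q_j(0)=0>Q_j'(0)$, carry no force and are discarded. We shall partition the others into sets $A$ and $B$ so that, for some $\alpha\ge1$:
\begin{itemize}
\item[(a)] for $j\in A$, $Q_j\sim d_js^{\alpha_j}$ with $d_j>0$ and $0\le\alpha_j\le\alpha$; if $\alpha_j>0$, then also $Q_j'\sim\alpha_jd_js^{\alpha_j-1}$;
\item[(b)] for $j\in B$, $Q_j(0)=Q_j'(0)=0$;
\item[(c)] $\cD=O(s^{5\alpha/2})$;
\item[(d)] $\alpha^+:=2+3\beta/2>\alpha$, where $\beta$ is the least $\alpha_j$ among the $j\in A$ adjacent to $B$, and $\beta=\infty$ if there are none.
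\end{itemize}
To begin, let $B$ contain all contacts satisfying (b), and let $\alpha=1$. Then \eqref{fb} gives $\cD'\le C\cD+Cs^{3/2}$, and (c) follows.

Assume (a)--(d). For $j\in B$, \eqref{coop} and \eqref{fb} give $|Q_j''|\le Cs^{3\beta/2}+C\sum_{l\in B}|Q_l|$. Hence $|Q_j|+s|Q_j'|=O(s^{\alpha^+})$, where $s^\infty$ means zero. In \eqref{cD} use the second bound of \eqref{fb} on $A$, and the first on $B$. This gives
$$\cD'\le\frac\alpha s\,\cD+Cs^{5\alpha^+/2-1}.$$
By (c), $s^{-\alpha}\cD\to0$. Integrating, we find $\cD=O(s^{5\alpha^+/2})$. If $\beta=\infty$ this says that $\cD=0$ for small $s$, a contradiction.

If $\beta<\infty$, then \eqref{fb} and (d) give $F_j\sim V_j'(Q_j)$ for $j\in A$. Let $j\in B$ be adjacent to a contact in $A$ with exponent $\beta$. The neighbouring forces enter \eqref{coop} with positive signs, so $Q_j''\sim d\,s^{3\beta/2}$ for some $d>0$. Move all such $j$ to $A$, with exponent $\alpha^+$, and replace $\alpha$ by $\alpha^+$. Then $\beta$ increases strictly, and (a)--(d) hold again with a smaller set $B$. After finitely many steps $\beta=\infty$. Thus $\cD\equiv0$ and $\tilde x=x$.

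Now return to the original time variable and consider a rigid limit. Its impulses $\Lambda_j$ at $t=0$ act along the axis, and $\zeta_j:=\Lambda_j-\int_0^\infty F_j\,ds\ge0$. In particular the $F_j$ are integrable, so the $v_j^+$ exist. Since $Q_j$ is Lipschitz, we also get $(Q_j)_+\to0$. Hence $\frac12\sum m_j(v_j^+)^2=\cE_0$ and $v_j^+\le v^+_{j+1}$. With $\zeta_0=\zeta_N=0$, the kinetic energy of the limit just after the impact is
$$\cE_0+\sum_j\zeta_j(v_{j+1}^+-v_j^+)+\sum_j\frac{(\zeta_{j-1}-\zeta_j)^2}{2m_j}.$$
This cannot exceed $\cE_0$, so all $\zeta_j$ vanish.\qed

\appendix
\section{Appendix: Existence of weak solutions}\label{app}

We prove theorem \ref{exist}, with $\e$ fixed and small. Take increasing finite dimensional subspaces $\mathcal Y_l\subset\prod_iH^3(\Omega_i)$ which contain the affine maps and have dense union. With $\eta=1/l$, put
$$\Pi_l(y)=A_l\sum_{i<j}\int_{\Omega_i}\int_{\Omega_j}\bigl(\eta^2-|y_j(Y)-y_i(X)|^2\bigr)_+^2\,dYdX .$$
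Multiply the initial centres by $1+C\eta$. For $C$ large the convex bodies are then more than $\eta$ apart, so that $\Pi_l=0$ initially. Solve Newton's equations in $\mathcal Y_l$, with kinetic energy $\frac12\|\pt y\|_{L^2}^2$ and potential $\mathcal P+\Pi_l$. The energy stays equal to $\cE_0$. By lemma \ref{dec} the gradients stay in a compact set on which the $W_i$ are $C^3$, so the solution $y^l$ is global.

The maps $y_i^l(t)$ are $2$-Lipschitz. If two deformed bodies came within distance $\eta(1-\eta)$, the corresponding double integral would be at least some $c(\eta)>0$. We exclude this by choosing $A_l>\cE_0/c(\eta)$.

Along a subsequence $y^l\to y$ weak* in $\cX$, and in $C^1$ locally uniformly in time. The energy inequality holds by lower semicontinuity. The open sets $y_i(t,\Omega_i)$ are disjoint, because an overlap would persist under $C^1$-small perturbations.

The penalty contributes to the right side of \eqref{eq} the terms
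$$\int\omega\cdot\bigl(\phi_j(Y)-\phi_i(X)\bigr)\,d\lambda_{ij}^l,\qquad\omega=\frac{y_j^l(Y)-y_i^l(X)}{|y_j^l(Y)-y_i^l(X)|}.$$
Here $\lambda^l_{ij}\ge0$ is supported where $\eta(1-\eta)\le|y^l_j(Y)-y^l_i(X)|\le\eta$. Suppose that points $(t_l,X_l,Y_l)$ of these supports converge to $(t,X,Y)$, and that the corresponding vectors $\omega$ converge to $\omega_*$. Then $y_i(t,X)=y_j(t,Y)$.

Let $v$ point from $X$ into $\Omega_i$. By convexity $X_l+\eta v\in\overline\Omega_i$ for large $l$, so $|y_i^l(X_l+\eta v)-y_j^l(Y_l)|\ge\eta(1-\eta)$. In the limit $|\nabla y_i(t,X)v-\omega_*|\ge1$. Replacing $v$ by small multiples gives $\omega_*\cdot\nabla y_i(t,X)v\le0$ for all such $v$. This forces $X\in\partial\Omega_i$ and $\omega_*=n_i(t,X)$. In the same way $Y\in\partial\Omega_j$ and $\omega_*=-n_j(t,Y)$.

Extend $n_i$ continuously to $\overline\Omega_i$. We have shown that $\omega-n_i\to0$ uniformly on the supports, over bounded time intervals. By \eqref{star}, $\omega\cdot(c_j^l-c_i^l)\ge c/2$ there for large $l$. The test function $\theta(t)c_i^l(t)$ takes values in $\mathcal Y_l$, and shows that the $\lambda^l_{ij}$ have locally bounded mass. Their weak limits are supported as required by definition \ref{weak}(ii).

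We can now pass to the limit and obtain \eqref{eq} for $\phi\in C_c^1([0,\infty);\mathcal Y_l)$, for each fixed $l$. General $\phi\in\cX$ follow by density and mollification in time.\qed

\begin{thebibliography}{99}\small
\bibitem{alexander} R. K. Alexander, {\em The infinite hard-sphere system}, Ph.D. thesis, Berkeley, 1975.
\bibitem{ballard} P. Ballard, The dynamics of discrete mechanical systems with perfect unilateral constraints, {\em Arch. Ration. Mech. Anal.} 154 (2000).
\bibitem{bds} Y. Brenier, C. De Lellis and L. Sz\'ekelyhidi Jr., Weak-strong uniqueness for measure-valued solutions, {\em Comm. Math. Phys.} 305 (2011).
\bibitem{bp} G. Buttazzo and D. Percivale, On the approximation of the elastic bounce problem on Riemannian manifolds, {\em J. Differential Equations} 47 (1983).
\bibitem{cgk} A. \v Ce\v s\'ik, G. Gravina and M. Kampschulte, Inertial evolution of non-linear viscoelastic solids in the face of (self-)collision, {\em Calc. Var. Partial Differential Equations} 63 (2024).
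\bibitem{dst} S. Demoulini, D. M. A. Stuart and A. E. Tzavaras, Weak-strong uniqueness of dissipative measure-valued solutions for polyconvex elastodynamics, {\em Arch. Ration. Mech. Anal.} 205 (2012).
\bibitem{ejk} C. Eck, J. Jaru\v sek and M. Krbec, {\em Unilateral Contact Problems}, Chapman \& Hall/CRC, 2005.
\bibitem{fk} M. Friedrich and M. Kru\v z\'ik, On the passage from nonlinear to linearized viscoelasticity, {\em SIAM J. Math. Anal.} 50 (2018).
\bibitem{fjm} G. Friesecke, R. D. James and S. M\"uller, A theorem on geometric rigidity and the derivation of nonlinear plate theory from three-dimensional elasticity, {\em Comm. Pure Appl. Math.} 55 (2002).
\bibitem{gst} I. Gallagher, L. Saint-Raymond and B. Texier, {\em From Newton to Boltzmann: Hard Spheres and Short-range Potentials}, EMS, 2013.
\bibitem{hs} F. Herrmann and M. Seitz, How does the ball-chain work?, {\em Amer. J. Phys.} 50 (1982).
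\bibitem{hertz} H. Hertz, \"Uber die Ber\"uhrung fester elastischer K\"orper, {\em J. Reine Angew. Math.} 92 (1882).
\bibitem{hunter} S. C. Hunter, Energy absorbed by elastic waves during impact, {\em J. Mech. Phys. Solids} 5 (1957).
\bibitem{johnson} K. L. Johnson, {\em Contact Mechanics}, Cambridge University Press, 1985.
\bibitem{kim} J. U. Kim, A boundary thin obstacle problem for a wave equation, {\em Comm. Partial Differential Equations} 14 (1989).
\bibitem{ks} J. K. Knowles and E. Sternberg, On a class of conservation laws in linearized and finite elastostatics, {\em Arch. Ration. Mech. Anal.} 44 (1972).
\bibitem{ls} G. Lebeau and M. Schatzman, A wave problem in a half-space with a unilateral constraint at the boundary, {\em J. Differential Equations} 53 (1984).
\bibitem{love} A. E. H. Love, {\em A Treatise on the Mathematical Theory of Elasticity}, 4th ed., Cambridge University Press, 1927.
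\bibitem{morawetz} C. S. Morawetz, The decay of solutions of the exterior initial-boundary value problem for the wave equation, {\em Comm. Pure Appl. Math.} 14 (1961).
\bibitem{nesterenko} V. F. Nesterenko, Propagation of nonlinear compression pulses in granular media, {\em J. Appl. Mech. Tech. Phys.} 24 (1983).
\bibitem{ph} A. Z. Palmer and T. J. Healey, Injectivity and self-contact in second-gradient nonlinear elasticity, {\em Calc. Var. Partial Differential Equations} 56 (2017).
\bibitem{rayleigh} Lord Rayleigh, On the production of vibrations by forces of relatively long duration, with application to the theory of collisions, {\em Phil. Mag.} 11 (1906).
\bibitem{schatzman} M. Schatzman, A class of nonlinear differential equations of second order in time, {\em Nonlinear Anal.} 2 (1978).
\bibitem{stewart} D. E. Stewart, Rigid-body dynamics with friction and impact, {\em SIAM Rev.} 42 (2000).
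\bibitem{wilkinson} M. Wilkinson, On the non-uniqueness of physical scattering for hard non-spherical particles, {\em Arch. Ration. Mech. Anal.} 235 (2020).
\end{thebibliography}

\end{document}
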